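\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cMg}{\overline{\cM}_{g}}
\newcommand{\mult}{\mathrm{mult}}

\begin{document}

\title[Shafarevich finiteness for Jacobians]
{Shafarevich finiteness for Jacobians over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, apart from explicit hyperelliptic curves of even genus, a complex
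function field of one variable carries only finitely many non-isotrivial curves
of a given genus $g \ge 9$ whose Jacobians have good reduction outside a given
finite set. This extends the theorem of Parshin and Arakelov from $\cM_{g}$ to
the moduli space of curves of compact type, and determines all non-rigid
families of Jacobians in these genera.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-introduction}

Much of the birational geometry of $\cMg$ rests on inequalities for
one-parameter families of curves. They show that the log canonical divisor of
the pair $(\cMg, \delta)$ is ample (\cite{CH88}), and they identify the models
that appear when other coefficients are used, as in Moon's description of
Hassett's spaces (\cite{Moo11}). Such inequalities also control the curves lying
on the moduli space. By the theorem of Parshin and Arakelov
(\cite{Par68, Ara71}), a fixed complex curve has only finitely many non-constant
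maps to the interior $\cM_{g}$ of the pair.

One may ask whether this finiteness survives when part of the boundary is
dropped. The classical case is the pair $(\cMg, \delta_{irr})$. Its interior is
the moduli space of curves of compact type, which is the domain of the Torelli
map. The question is then the \emph{Shafarevich problem for Jacobians}: we fix
the places where the Jacobian may degenerate, and let the curve become reducible
anywhere.

We solve this problem for $g \ge 9$. Let $B$ be a smooth projective complex
curve and let $K = \CC(B)$. A smooth projective curve of genus $g$ over $K$ is
called \emph{exceptional} if $g$ is even and, over $\overline{K}$, the curve has
an equation
\begin{equation}\label{eqn-exceptional}
	y^{2} = P(x^{2} + p),
\end{equation}
where $P \in \CC[x]$ has degree $g+1$ and distinct roots, and
$p \in \overline{K} - \CC$.

\begin{theorem}\label{thm-mainintro}
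Let $g \ge 9$ and let $S \subset B$ be a finite set. Up to $K$-isomorphism,
there are only finitely many non-isotrivial, non-exceptional curves of genus $g$
over $K$ whose Jacobians have good reduction outside $S$. Their number is
bounded in terms of $g$, $|S|$ and the genus of $B$.
\end{theorem}

In particular, finiteness holds for all non-isotrivial curves of odd genus
$g \ge 9$. In every even genus the exceptional curves do violate it
(Remark \ref{rem-example}). The main point is a classification of the non-rigid
families (Proposition \ref{prop-classification}): the only families of Jacobians
over a product of two curves that vary in both directions are those which
produce \eqref{eqn-exceptional}.

We recall what was known. Over a number field, the finiteness of Jacobians with
good reduction outside $S$ is a case of Faltings' theorem on abelian varieties
(\cite{Fal83b}). Over $K$ the theorem on abelian varieties is false. Faltings
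showed that principally polarized abelian schemes over $B - S$ form a bounded
family, but that they can deform, even when they have no constant part
(\cite{Fal83a}). Saito classified the non-rigid ones (\cite{Sai93}), and
non-rigid loci in other moduli spaces are studied in \cite{VZ05, CHSZ24}. These
results do not decide whether a deformation can stay in the Torelli locus.
Arakelov's rigidity theorem does not decide it either, since the reducible
fibers may move along $B$.

Our proof draws on two earlier lines of work. The first is the use of Chern
class inequalities on fibered surfaces, as in the work of Vojta (\cite{Voj88})
and in that of Lu and Zuo on Shimura curves (\cite{LZ19}). We apply Reider's
method (\cite{Rei88}) to a rank two bundle which records the deformation of the
family, and whose second Chern class counts the moving nodes. Moriwaki's
inequality (\cite{Mor98}) makes this bundle unstable, and we deduce that the
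deformation is concentrated at three points or fewer of each fiber. The second
is the theory of deformations supported on a divisor
(\cite{CP95, BGN18, GST19}), which converts this information into maps to fixed
curves. The curves \eqref{eqn-exceptional} and the splitting of their Jacobians
are classical. The uniform bound is obtained as in Caporaso's uniform version of
the Parshin--Arakelov theorem (\cite{Cap02}).

Section \ref{sec-glossary} fixes notation and collects facts on deformations and
Hodge bundles. Section \ref{sec-positivity} contains the numerical part of the
argument, Proposition \ref{prop-positivity}. The classification and
Theorem \ref{thm-mainintro} are proved in Section \ref{sec-proof}. We work over
$\CC$ throughout.

\section{A glossary of deformations and Hodge bundles}
\label{sec-glossary}

\begin{definition}
A \emph{semistable fibration} is a morphism $f : X \to B$ from a smooth
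projective surface to a smooth curve, whose fibers are connected reduced nodal
curves of genus $g \ge 2$ containing no $(-1)$-curve. Let
$\omega := \omega_{X/B}$ and let $F$ be the class of a fiber.
\begin{enumerate}
	\item We set $\kappa := \omega^{2}$ and $\lambda := \deg f_{*}\omega$.
	\item A separating node cuts its fiber into two connected curves, its
	\emph{sides}. Its \emph{type} is the smaller of their genera. We write
	$\delta_{i}$ for the number of separating nodes of type $i$, and
	$\delta_{irr}$ for the number of non-separating nodes.
	\item A fiber is of \emph{compact type} if all its nodes are separating.
\end{enumerate}
\end{definition}

The bundle $f_{*}\omega$ is nef (\cite{Fuj78}), and
$\kappa = 12\lambda - \delta_{irr} - \sum \delta_{i}$. The class $\kappa$ is
ample on $\cMg$ (\cite{CH88}), so $\kappa > 0$ when $f$ is not isotrivial. In
that case, if $B$ has genus $b$ and the fibers outside $S$ are of compact type,
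the Arakelov inequality for abelian schemes (\cite{Fal83a, Del87}) gives
\begin{equation}\label{eqn-arakelov}
	\kappa \le 12\lambda \le 6g\,(2b - 2 + |S|).
\end{equation}

Next we turn to first order deformations of a smooth curve $C$ of genus
$g \ge 9$. By Serre duality, a class $\xi \in H^{1}(T_{C})$ is a linear form on
$H^{0}(\omega_{C}^{2})$.

\begin{definition}[{\cite{CP95, GST19}}]
Let $\xi \in H^{1}(T_{C})$.
\begin{enumerate}
	\item We write $\theta_{\xi}$ for the symmetric form
	$(\alpha, \beta) \mapsto \xi(\alpha\beta)$ on $H^{0}(\omega_{C})$. It is the
	derivative of the period map in the direction $\xi$.
	\item The class $\xi$ is \emph{supported on} an effective divisor $D$ if it
	maps to zero in $H^{1}(T_{C}(D))$. Equivalently, $\xi$ vanishes on
	$H^{0}(\omega_{C}^{2}(-D))$. Equivalently again,
	$\omega_{C}(-D) \subset \omega_{C}$ lifts to the extension
	$0 \to \cO_{C} \to E_{\xi} \to \omega_{C} \to 0$ defined by $\xi$.
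\end{enumerate}
\end{definition}

Divisors of degree at most $6$ impose independent conditions on
$H^{0}(\omega_{C}^{2})$. So a class supported on two divisors of degree at most
$3$ is supported on their greatest common divisor. Thus if $\xi$ is supported on
some divisor of degree at most $3$, there is a smallest one. We call it the
\emph{support} of $\xi$.

If a non-constant map $\psi : C \to \Sigma$ to a fixed smooth curve deforms along
$\xi$, then $\xi$ maps to zero in $H^{1}(\psi^{*}T_{\Sigma})$. In other words,
$\xi$ is supported on the ramification divisor of $\psi$.

\begin{lemma}\label{lem-kernel}
Suppose that $\xi$ has support $D$ of degree $d \le 3$ and that
$\theta_{\xi} \ne 0$. If $C$ is hyperelliptic, assume that $\xi$ is invariant
under the hyperelliptic involution. If $C$ is a triple cover of $\PP^{1}$,
assume that this cover deforms along $\xi$. Then
$\ker \theta_{\xi} = H^{0}(\omega_{C}(-D))$.
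\end{lemma}

\begin{proof}
The kernel clearly contains $H^{0}(\omega_{C}(-D))$. As $D$ is minimal,
$\omega_{C}(-D)$ is a subbundle of $E_{\xi}$ with quotient $\cO_{C}(D)$. Hence
\[
	\dim \ker \theta_{\xi} = h^{0}(E_{\xi}) - 1
	\le h^{0}(\omega_{C}(-D)) + h^{0}(D) - 1,
\]
which settles the case $h^{0}(D) = 1$. Otherwise $h^{0}(D) = 2$, and
$H^{0}(\omega_{C}(-D))$ has codimension $d - 1$. It remains to exclude the case
where $d = 3$ and $\theta_{\xi}$ has rank one.

Suppose that $C$ is hyperelliptic. Write $\theta_{\xi} = \ell^{2}$ for a linear
form $\ell$ on $H^{0}(\omega_{C})$. The point $[\ell]$ lies on every quadric
containing the canonical image of $C$, which is a rational normal curve. So it
lies on that curve, and corresponds to a fiber $A$ of the double cover.
Invariant quadratic differentials are sums of products of one-forms, so $\xi$
kills those that vanish on $A$. It also kills all anti-invariant ones. Thus
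$\xi$ is supported on $A$, contrary to $d = 3$.

Suppose that $C$ is not hyperelliptic. Then $D = w^{*}(0)$ for a triple cover
$w : C \to \PP^{1}$. Every section of $w^{*}\cO(3)$ comes from $\PP^{1}$. Indeed,
the discriminant of any other section would be a nonzero section of $\cO(18)$
vanishing on the branch divisor, whose degree is $2g + 4 > 18$.

Represent $\xi$ by a polar part $\eta \in H^{0}(T_{C}(D)|_{D})$. Its polar
divisor is exactly $D$. Since $w$ deforms along $\xi$, the polar part $dw(\eta)$
comes from a global section of $w^{*}T_{\PP^{1}}(D) = w^{*}\cO(3)$. Therefore
$dw(\eta) = c\,w^{-1}\partial_{w}$ for a constant $c$. At a point of
multiplicity $r$ in $D$, the left side has a pole of order $r - (r-1) = 1$. So
$c \ne 0$, and $D = x_{1} + x_{2} + x_{3}$ is reduced. Up to a nonzero factor,
\[
	\theta_{\xi}(\alpha, \alpha) = a_{1}^{2} + a_{2}^{2} + a_{3}^{2},
	\qquad a_{j} := (\alpha/dw)(x_{j}).
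\]
The vectors $(a_{1}, a_{2}, a_{3})$ fill a plane. It is the plane
$\sum a_{j} = 0$, because the trace of $\alpha$ to $\PP^{1}$ vanishes. The form
$\sum a_{j}^{2}$ is non-degenerate there, so $\theta_{\xi}$ has rank two.
\end{proof}

We need the following local form of the Castelnuovo--de Franchis theorem.

\begin{theorem}[{\cite[Theorem 1.5]{GST19}}]\label{thm-CdF}
Let $\cC \to \Delta$ be a family of smooth projective curves over a disk. Let
$\alpha_{1}, \cdots, \alpha_{k}$, with $k \ge 2$, be closed holomorphic
one-forms on $\cC$ that are linearly independent on a general fiber and satisfy
$\alpha_{i} \wedge \alpha_{j} = 0$. After shrinking $\Delta$, they are
pull-backs of holomorphic forms under a morphism from $\cC$ to a smooth
projective curve.
\end{theorem}

The last lemma is a standard consequence of Deligne's semisimplicity theorem;
compare \cite{VZ05}.

\begin{lemma}\label{lem-splitting}
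Let $U_{1}, U_{2}$ be smooth connected algebraic curves, with local coordinates
$t, u$. Let $\HH$ be the local system of first complex cohomology groups of a
polarized abelian scheme over $U_{1} \times U_{2}$, and let
$\EE \subset \HH \otimes \cO$ be the Hodge bundle. There is a decomposition
$\HH = \HH_{1} \oplus \HH_{2}$ of complex variations of Hodge structure such
that, in a local flat trivialization,
\[
	\EE(t, u) = \EE_{1}(t) \oplus \EE_{2}(u), \qquad \EE_{i} \subset \HH_{i}.
\]
\end{lemma}

\begin{proof}
By \cite[Proposition 1.13]{Del87}, a polarizable complex variation on a smooth
quasi-projective variety is a direct sum of such variations with irreducible
local systems, and an irreducible local system carries at most one of them, up
to a shift of the Hodge types. Let $\VV$ be an irreducible summand of $\HH$. As
a local system, $\VV = \VV' \boxtimes \VV''$ with irreducible factors. These
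occur in the restrictions of $\VV$ to the two rulings, so they carry polarizable
variations. By uniqueness, $\VV$ is their tensor product as a variation, up to a
shift. Since $\VV$ has at most two Hodge types, one of $\VV'$, $\VV''$ has a
single type. Put $\VV$ in $\HH_{1}$ if $\VV''$ has a single type, and in
$\HH_{2}$ otherwise.
\end{proof}

\section{A positivity result on fibered surfaces}
\label{sec-positivity}

The next proposition will be applied to a first order deformation of a fibration
in which the nodes in $Z$ move along the base.

\begin{proposition}\label{prop-positivity}
Let $f : X \to B$ be a non-isotrivial semistable fibration of genus $g \ge 9$.
Let $Z$ be the set of all nodes of a finite, possibly empty, collection of
fibers, each of compact type and without rational components. Let $E$ be a rank
two vector bundle on $X$ with $\det E = \omega$, and let $s$ be a section whose
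zero scheme is the reduced set $Z$, so that
\begin{equation}\label{eqn-extension}
	0 \to \cO_{X} \stackrel{s}{\to} E \to \omega \otimes I_{Z} \to 0
\end{equation}
is exact. Suppose that the class $\xi$ of this extension on a general fiber is
nonzero. Then $\xi$ is supported on a divisor of degree at most $3$.
\end{proposition}

\begin{remark}
The proof also shows that $Z$ cannot be empty, which is Arakelov's rigidity
theorem. The absence of rational components is used in an essential way. In the
application it will follow from Hodge theory.
\end{remark}

The proof relies on two known inequalities.

\begin{theorem}[Moriwaki, \cite{Mor98}]\label{thm-Moriwaki}
Every semistable fibration of genus $g$ satisfies
\[
	(8g+4)\lambda \ge g\,\delta_{irr}
	+ \sum_{1 \le i \le g/2} 4i(g-i)\,\delta_{i}.
\]
\end{theorem}

\begin{theorem}[Bogomolov, \cite{Bog79, Rei88}]\label{thm-Bogomolov}
Let $E$ be a rank two vector bundle on a smooth projective surface with
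$c_{1}(E)^{2} > 4c_{2}(E)$. Then there is an exact sequence
\[
	0 \to A \to E \to A' \otimes I_{W} \to 0,
\]
where $W$ is a finite subscheme and $A, A'$ are line bundles such that
$(A - A')^{2} > 0$ and $(A - A') \cdot H > 0$ for every ample $H$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop-positivity}]
Let $N := |Z| = c_{2}(E)$. There are four steps.

\medskip

\textsf{Step 1.} The bundle $E$ is unstable.

\medskip

For $z \in Z$ of type $i$, set
\[
	k_{z} := \frac{12\,i(g-i)}{2g+1} - 1.
\]
Then $k_{z} \ge (10g - 13)/(2g+1) > 4$, because $g \ge 9$. By
Theorem \ref{thm-Moriwaki},
\begin{equation}\label{eqn-kappa}
	\kappa \ge \sum_{z \in Z} k_{z}.
\end{equation}
Since also $\kappa > 0$, we have $c_{1}(E)^{2} = \kappa > 4N$. Take $A$, $A'$
and $W$ as in Theorem \ref{thm-Bogomolov}. The Hodge index theorem gives
$(A - A') \cdot F > 0$, that is, $A \cdot F > g - 1 > A' \cdot F$.

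The section $s$ has no zero on a general fiber, so it is not a section of $A$.
Its image in $A'$ therefore defines an effective divisor $D$, which contains
$Z$. Now $A = \omega(-D)$, and the composition $A \to E \to \omega$ is the
natural inclusion. So $\xi$ is supported on the restriction of $D$ to the
general fiber. Put
\[
	d := D \cdot F, \qquad \tau := \frac{d}{2g-2}.
\]
We must show that $d \le 3$. As $\xi \ne 0$, we have $0 < \tau < 1/2$. Computing
$c_{2}(E)$ from the destabilizing sequence, we find
\begin{equation}\label{eqn-c2}
	\omega \cdot D - D^{2} \le N.
\end{equation}

\medskip

\textsf{Step 2.} Let $\mu_{z} := \mult_{z}D \ge 1$. Then
\begin{equation}\label{eqn-selfintersection}
	D^{2} \ge \sum_{z \in Z} (\mu_{z} - 1).
\end{equation}

\medskip

By \eqref{eqn-c2}, it is enough to prove that
$\omega \cdot G \ge \sum_{z \in Z} \mult_{z}G$ for every irreducible curve
$G \subset X$. If $G$ lies in a fiber and misses $Z$, this says
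$\omega \cdot G \ge 0$, which holds by semistability. If $G$ lies in a fiber and
meets $Z$, it is smooth of positive genus, and
$\omega \cdot G = 2g(G) - 2 + |G \cap Z|$.

Suppose that $G$ is horizontal, and let $\nu : \widetilde{G} \to X$ be its
normalization. A section of the dualizing sheaf of a nodal curve has residue
zero at a separating node, so it vanishes there. Thus the evaluation map
$f^{*}f_{*}\omega \to \omega$ has image in $\omega \otimes I_{Z}$. It is
surjective along smooth fibers. On $\widetilde{G}$ we obtain a nonzero map from
the nef bundle $\nu^{*}f^{*}f_{*}\omega$ to a line bundle of degree
$\omega \cdot G - \sum \mult_{z}G$. This degree is therefore non-negative.

\medskip

\textsf{Step 3.} If $\mu_{z} = 1$ and $Y$ is a side of $z$, then
$D \cdot Y \ge 1$.

\medskip

Let $G$ be a component of $Y$. The section $s|_{G}$ has simple zeros at
$Z \cap G$, so there is an exact sequence
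\[
	0 \to \cO_{G}(Z \cap G) \to E|_{G} \to \omega_{G} \to 0.
\]
The map $E|_{G} \to \cO_{G}(D)$ is nonzero, as $W$ is finite. Hence one of the
two outer line bundles maps non-trivially to $\cO_{G}(D)$. Both have sections,
since $g(G) \ge 1$. So $D \cdot G \ge 0$, and in case of equality $\cO_{G}(D)$
is trivial.

Assume that $D \cdot Y = 0$. Each component of $Y$ has degree zero against $D$
and meets $D$ at a point of $Z$, so it lies in $D$. Since $\mu_{z} = 1$, the
effective divisor $D - Y$ does not pass through $z$. On the component
$G \subset Y$ containing $z$ we have $\cO_{G}(D - Y) \cong \cO_{G}(z)$. So $z$
is linearly equivalent to another point of $G$, which is impossible in positive
genus.

\medskip

\textsf{Step 4.} The Hodge index theorem forces $d \le 3$.

\medskip

For $z \in Z$ of type $i$, choose a side $Y_{z}$ of genus $i$, and set
\[
	a_{z} := D \cdot Y_{z}, \qquad m_{z} := \omega \cdot Y_{z} = 2i - 1,
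	\qquad c_{z} := a_{z} - m_{z}\tau.
\]
The divisor $Y_{z}$ has degree $-1$ on its component through $z$, degree $1$ on
the other component through $z$, and degree $0$ on all remaining components of
fibers. It follows that $Y_{z}^{2} = -1$ and $Y_{z} \cdot Y_{z'} = 0$ for
$z \ne z'$. The class $D - \tau\omega + \sum c_{z}Y_{z}$ is orthogonal to $F$,
so its square is not positive:
\[
	D^{2} - 2\tau\,\omega \cdot D + \tau^{2}\kappa + \sum_{z \in Z} c_{z}^{2}
	\le 0.
\]
Together with \eqref{eqn-c2}, this gives
\begin{equation}\label{eqn-index}
	(1 - 2\tau)D^{2} - 2\tau N + \tau^{2}\kappa + \sum_{z \in Z} c_{z}^{2} \le 0.
\end{equation}
In particular $N > 0$, as $D^{2} \ge 0$ and $\kappa > 0$. Insert
\eqref{eqn-kappa} and \eqref{eqn-selfintersection} into \eqref{eqn-index}. We
find a node $z$, of type $i$ say, for which (omitting the index $z$)
\begin{equation}\label{eqn-local}
	(1 - 2\tau)(\mu - 1) - 2\tau + k\tau^{2} + (a - m\tau)^{2} \le 0.
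\end{equation}

If $\mu \ge 2$, the left side is at least
$1 - 4\tau + k\tau^{2} > (1 - 2\tau)^{2}$, a contradiction. So $\mu = 1$, and
$a \ge 1$ by \textsf{Step 3}. By \eqref{eqn-local}, the polynomial
$(k + m^{2})x^{2} - 2(am + 1)x + a^{2}$ has a real root. Its discriminant yields
\[
	k \le \frac{2am + 1}{a^{2}} \le 2m + 1 = 4i - 1.
\]
By the definition of $k$, this means $i \ge (g-1)/3$. Since $i(g-i)$ is
increasing for $i \le g/2$, we obtain $k \ge (4g - 7)/3$. Finally
\eqref{eqn-local} implies $k\tau \le 2$, and so
\[
	d = (2g - 2)\tau \le \frac{12(g-1)}{4g - 7} < 4. \qedhere
\]
\end{proof}

\section{Proof of the main theorem}
\label{sec-proof}

We now prove Theorem \ref{thm-mainintro}, which we restate.

\begin{theorem}\label{thm-main}
For $g \ge 9$ and $b, n \ge 0$ there is a number $c(g, b, n)$ with the following
property. If $B$ is a smooth projective curve of genus $b$ and $S \subset B$ has
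$n$ points, then there are at most $c(g, b, n)$ non-isotrivial, non-exceptional
curves of genus $g$ over $\CC(B)$ whose Jacobians have good reduction outside
$S$.
\end{theorem}

Let $g$ be even, let $\Lambda \subset \PP^{1}$ be a set of $g + 1$ points, and
let $p \ne q$ be two further points. Let $\Sigma_{\Lambda, p}$ be the double
cover of $\PP^{1}$ branched over $\Lambda \cup \{p\}$. It has genus $g/2$. We
define
\[
	C_{\Lambda, p, q} := \mbox{the normalization of }
	\Sigma_{\Lambda, p} \times_{\PP^{1}} \Sigma_{\Lambda, q}.
\]
If $q = \infty$ and $\Lambda$ is the zero set of $P$, this is the curve
$y^{2} = P(x^{2} + p)$.

\begin{remark}\label{rem-example}
\begin{enumerate}
	\item The exceptional curves have to be excluded. Let $P$ be as in
	\eqref{eqn-exceptional}, with zero set $\Lambda$, and let
	$S = \Lambda \cup \{\infty\}$. For $q \in \CC - \Lambda$, the equations
	\[
		y_{1}^{2} = (x - t)P(x), \qquad y_{2}^{2} = (x - q)P(x)
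	\]
	define the curve $C_{\Lambda, t, q}$ over $\CC(t)$. Its Jacobian is
	isogenous to $J(\Sigma_{\Lambda, t}) \times J(\Sigma_{\Lambda, q})$, so it
	has good reduction outside $S$. The curve itself has exactly one singular
	fiber outside $S$. This fiber lies over $t = q$ and consists of two copies
	of $\Sigma_{\Lambda, q}$ meeting in a node. Different values of $q$
	therefore give non-isomorphic curves.
	\item The Jacobian of an exceptional curve degenerates where $p$ meets
	$\Lambda$. So for $S = \emptyset$ there is no exception in any genus
	$g \ge 9$.
	\item Our argument does not cover $g \le 8$, where Moriwaki's inequality no
	longer gives $k_{z} > 4$ for an elliptic tail.
\end{enumerate}
\end{remark}

The theorem will follow from the next classification.

\begin{proposition}\label{prop-classification}
Let $U_{1}, U_{2}$ be smooth connected algebraic curves. Consider a smooth
projective curve of genus $g \ge 9$ over $\CC(U_{1} \times U_{2})$ whose
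Jacobian extends to a polarized abelian scheme over $U_{1} \times U_{2}$.
Suppose that the Kodaira--Spencer classes $\xi_{1}, \xi_{2}$ in the directions
of $U_{1}, U_{2}$ are both generically nonzero. Then $g$ is even, and on a small
bidisk around a general point the fibers are
\[
	C_{t, u} \cong C_{\Lambda,\, p(t),\, q(u)}
\]
for a fixed set $\Lambda$ and non-constant holomorphic maps $p, q$ to $\PP^{1}$.
\end{proposition}

\begin{proof}
After finite \'etale covers of $U_{1}$ and $U_{2}$, the $3$-torsion of the
abelian scheme is constant. Let $B_{i}$ be the smooth completion of $U_{i}$. By
Raynaud's criterion (\cite[IX, 4.7]{SGA7}) and \cite[Theorem 2.4]{DM69}, the
curve extends to a family of stable curves over the complement of a finite set
in $B_{1} \times B_{2}$. Its fibers over $U_{1} \times U_{2}$ are of compact
type. Call a component of the discriminant \emph{moving} if it dominates both
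factors. We use the decomposition of Lemma \ref{lem-splitting}.

\medskip

\textsf{Step 1.} Over a very general point of a moving component $\Gamma$, the
fiber has no rational component, and the smoothing parameter of each node
vanishes to order one along $\Gamma$.

\medskip

Work on a bidisk around a general point of $\Gamma$, with coordinates such that
$\Gamma = \{t = u\}$, and trivialize $\HH$. Let $G_{j}$ be the components of the
central fiber, so that $\HH = \bigoplus H^{1}(G_{j})$. In an adapted symplectic
basis the period matrix consists of blocks $\Pi_{jl}$. Fix a node $z$ with sides
$Y, Y'$, and let $e$ be the flat projector onto $H^{1}(Y)$ along $H^{1}(Y')$. It
induces a holomorphic map
\[
	\beta(t, u) : \EE(t, u) \to \HH/\EE(t, u).
\]
The zero scheme of $\beta$ is defined by the blocks $\Pi_{jl}$ with
$G_{j} \subset Y$ and $G_{l} \subset Y'$. So $\beta$ vanishes on $\Gamma$. It
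does not vanish identically, because the polarized Jacobian of a smooth curve is
indecomposable.

We claim that $\beta$ vanishes only to first order along $\Gamma$. Suppose not.
Write $e_{ij} : \HH_{j} \to \HH_{i}$ and $\beta_{ij}$ for the components of $e$
and $\beta$. Each of $\beta_{11}$, $\beta_{22}$ depends on one variable only and
vanishes on $\Gamma$, so both are zero. Along $\Gamma$, the map $e_{21}$
respects the Hodge decompositions. Hence
\[
	I(t) := e_{21}\EE_{1}(t) = e_{21}\HH_{1} \cap \EE_{2}(t),
\]
and this space has constant dimension. By assumption
$\partial_{t}\beta_{21} = 0$ on $\Gamma$. This says that
$e_{21}\alpha'(t) \in \EE_{2}(t)$ for every section $\alpha(t)$ of $\EE_{1}$.
So $e_{21}\alpha'(t) \in I(t)$, and $I(t)$ is constant. Then
$e_{21}\EE_{1}(t) = I(u) \subset \EE_{2}(u)$ for all $(t, u)$, that is,
$\beta_{21} = 0$. By symmetry $\beta_{12} = 0$. Thus $\beta = 0$, a
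contradiction which proves the claim.

Consequently, outside a discrete subset of $\Gamma$, some block $\Pi_{jl}$ with
$G_{j} \subset Y$ and $G_{l} \subset Y'$ has nonzero differential. In particular
$G_{j}$ and $G_{l}$ have positive genus. On the universal deformation space of
the fiber, $\Pi_{jl}$ vanishes wherever a node on the path from $G_{j}$ to
$G_{l}$ persists. It is therefore divisible by the product of the smoothing
parameters of these nodes. So the path consists of $z$ alone, and the smoothing
parameter of $z$ has nonzero differential on our bidisk. As $z$ was arbitrary,
the assertion follows.

\medskip

\textsf{Step 2.} On every smooth fiber, $\xi_{1}$ and $\xi_{2}$ are supported on
divisors of degree at most $3$.

\medskip

Take a very general $u_{0} \in U_{2}$ and a small disk $\Delta$ around it. In
suitable local coordinates, each node of the stable family over
$B_{1} \times \Delta$ has an equation $xy = t^{r}$ or, by \textsf{Step 1},
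$xy = t - u$. Resolve the singularities $xy = t^{r}$ minimally. We obtain a
smooth threefold $\cX \to B_{1} \times \Delta$ whose nodes are either
\emph{fixed}, with equation $xy = t$, or \emph{moving}, with equation
$xy = t - u$. Its fiber $X$ over $u_{0}$ is a non-isotrivial semistable
fibration over $B_{1}$. Let $Z \subset X$ be the set of moving nodes.

Let $T$ be the sheaf of vector fields on $\cX$ tangent to the fibers of
$\cX \to B_{1}$. It is locally free of rank two. At a smooth point of a fiber,
with coordinates $(x, t, u)$, it has the basis $\partial_{x}, \partial_{u}$. At
a fixed node, with coordinates $(x, y, u)$, it has the basis
$x\partial_{x} - y\partial_{y}, \partial_{u}$. At a moving node, with
coordinates $(x, y, t)$, it has the basis $\partial_{x}, \partial_{y}$.

Put $E := T^{\vee}|_{X}$ and $s := du$. These descriptions show that the zero
scheme of $s$ is the reduced set $Z$, and that we have a sequence
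\eqref{eqn-extension}. Its class on a smooth fiber is $\xi_{2}$. By
\textsf{Step 1}, Proposition \ref{prop-positivity} applies. So $\xi_{2}$ is
supported in degree at most $3$ on a Zariski dense set of fibers. The condition
is closed, so it holds on all smooth fibers. The same argument applies to
$\xi_{1}$.

\medskip

\textsf{Step 3.} A general fiber is a double cover of a curve of genus $g/2$ in
two ways.

\medskip

From now on we work over a dense Zariski open set with the following properties.
The fibers are smooth, of constant gonality, and their automorphism groups form
a finite \'etale group scheme. In particular $\xi_{1}$ and $\xi_{2}$ are
invariant under all automorphisms. If the fibers are trigonal, their unique
triple covers of $\PP^{1}$ vary holomorphically. The forms $\theta_{\xi_{i}}$
are nonzero, which can be arranged by the Torelli theorem. Finally, the supports
$D_{i}$ of the $\xi_{i}$ form relative divisors. Lemma \ref{lem-kernel} gives
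\begin{equation}\label{eqn-kernel}
	\ker \theta_{\xi_{i}} = H^{0}(\omega_{C}(-D_{i}))
\end{equation}
on each fiber $C$.

Let $g_{i}$ be the rank of $\EE_{i}$. Since $g_{1} + g_{2} = g$, we may assume
that $g_{2} \ge g/2$. Fix a point $(t_{0}, u_{0})$ with fiber $C$, and let $\cC$
be the family over a small disk in the $t$-direction. A class
$\alpha \in \EE_{2}(u_{0})$ is represented by a holomorphic form on every fiber
of $\cC$, and the periods of these forms are constant. Integrate them along the
fibers, starting from a section of $\cC$, and take the differential. The result
is a closed holomorphic one-form $\widetilde{\alpha}$ on $\cC$. Moreover
$\alpha \in \ker \theta_{\xi_{1}}$, so on each fiber $\alpha$ vanishes along
$D_{1}$ by \eqref{eqn-kernel}.

Since $\xi_{1}$ is supported on $D_{1}$ and $H^{0}(T_{C}(D_{1})) = 0$, the
Kodaira--Spencer class of $\cC$ vanishes in the vector bundle with fibers
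$H^{1}(T_{C}(D_{1}))$. Hence $\partial_{t}$ lifts to a meromorphic vector field
$v$ on $\cC$ whose vertical part has poles bounded by $D_{1}$. The function
$\widetilde{\alpha}(v)$ is then holomorphic, so it depends on $t$ only.
Subtracting a form pulled back from the disk, we may assume that
$\widetilde{\alpha}(v) = 0$. The forms $\widetilde{\alpha}$ are now pointwise
proportional. By Theorem \ref{thm-CdF}, they come from a fixed curve
$\Sigma_{2}$ through a morphism $\cC \to \Sigma_{2}$.

Let $n_{2}$ be the degree of $C \to \Sigma_{2}$, and let $R_{2}$ be its
ramification divisor. The nonzero class $\xi_{1}$ is supported on $R_{2}$. So
$R_{2} \ne 0$, and therefore $n_{2} \ge 2$ and $\deg R_{2} \ge 2$. By the
Riemann--Hurwitz formula,
\[
	\frac{g}{2} \le g_{2} \le g(\Sigma_{2})
	= 1 + \frac{2g - 2 - \deg R_{2}}{2n_{2}} \le \frac{g}{2}.
\]
Thus $g$ is even, $g_{2} = g/2$ and $n_{2} = \deg R_{2} = 2$. If $\sigma_{2}$
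is the covering involution, then $\EE_{2} = H^{0}(\omega_{C})^{\sigma_{2}}$.

Now $g_{1} = g/2$ as well. Exchanging the two factors, we obtain an involution
$\sigma_{1}$ with two fixed points, such that
$\EE_{1} = H^{0}(\omega_{C})^{\sigma_{1}}$ and the quotient
$\Sigma_{1} := C/\sigma_{1}$ does not vary with $u$.

\medskip

\textsf{Step 4.} Identification of the family.

\medskip

The divisor $D_{1}$ is nonzero and is contained in the fixed locus $R_{2}$ of
$\sigma_{2}$. It is preserved by $\sigma_{1}$, because $\xi_{1}$ is. So the
involutions $\sigma_{2}$ and $\sigma_{1}\sigma_{2}\sigma_{1}$ have a common
fixed point. The stabilizer of a point is cyclic, hence they are equal, and
$\sigma_{1}$ commutes with $\sigma_{2}$. It follows that $\sigma_{i}$ acts by
$1$ on $\EE_{i}$ and by $-1$ on the other summand. In particular the
$\sigma_{i}$ depend continuously on $(t, u)$, and $\sigma_{1}\sigma_{2}$ is a
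hyperelliptic involution.

Consider the cover $C \to C/\langle \sigma_{1}, \sigma_{2} \rangle = \PP^{1}$.
The two fixed points of $\sigma_{2}$ lie over one point $p$, those of
$\sigma_{1}$ lie over one point $q$, and the $2g + 2$ fixed points of
$\sigma_{1}\sigma_{2}$ lie over a set $\Lambda$ of $g + 1$ points. So
\[
	\Sigma_{1} = \Sigma_{\Lambda, p}, \qquad \Sigma_{2} = \Sigma_{\Lambda, q},
	\qquad C = C_{\Lambda, p, q}.
\]
On a bidisk, normalize three points of $\Lambda$ to be $0, 1, \infty$. A
hyperelliptic curve of genus at least two determines its normalized, ordered
branch points up to finitely many choices. Therefore $(\Lambda, p)$ is
independent of $u$, and $(\Lambda, q)$ is independent of $t$. The maps $p$ and
$q$ are non-constant because $\xi_{1}$ and $\xi_{2}$ are nonzero.
\end{proof}

It remains to combine this classification with boundedness.

\begin{proof}[Proof of Theorem \ref{thm-main}]
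Let $U' \to B - S$ be the Galois \'etale cover defined by the intersection of
the kernels of all homomorphisms
$\pi_{1}(B - S) \to \mathrm{GL}_{2g}(\mathbb{F}_{3})$, and let $B'$ be its
smooth completion. Its degree $r$ is bounded in terms of $g$, $b$ and $n$. Each
curve in the theorem acquires a symplectic level $3$ structure over $\CC(B')$.
A curve over $\CC(B')$ has at most $(84(g-1))^{r}$ forms over $\CC(B)$. So it
suffices to count the resulting curves over $\CC(B')$.

Let $M_{g}[3]$ and $A_{g}[3]$ be the fine moduli spaces of curves and of
principally polarized abelian varieties with level $3$ structure. Let
$\overline{M}$ be the normalization of the coarse space $\overline{M}_{g}$ in
$M_{g}[3]$, and let $M^{ct} \subset \overline{M}$ be the locus of compact type.
The Torelli map extends to a morphism $M^{ct} \to A_{g}[3]$, because $M^{ct}$ is
normal and $A_{g}[3] \to A_{g}$ is finite.

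Let $\mathcal{T}$ be the set of non-constant morphisms
$\phi : B' \to \overline{M}$ that meet $M_{g}[3]$, send $U'$ into $M^{ct}$, and
define a non-exceptional curve over $\CC(B')$. Each of our curves gives an
element of $\mathcal{T}$. The curve defined by any $\phi \in \mathcal{T}$ has
semistable reduction, so \eqref{eqn-arakelov} bounds the degree of $\phi$ with
respect to the ample class $\kappa$. Thus $\mathcal{T}$ lies in a finite type
part of the scheme $\mathrm{Hom}(B', \overline{M})$. A non-isotrivial curve is
exceptional exactly when $g$ is even and, for some $P$, infinitely many of its
fibers have the form $y^{2} = P(x^{2} + p)$ with $p \in \CC$. This is a
constructible condition on $\phi$ by Chevalley's theorem. So are the other
conditions, and hence $\mathcal{T}$ is constructible.

Suppose that $\mathcal{T}$ is infinite. Then there is a non-constant morphism
from a smooth connected curve $U_{2}$ to $\mathrm{Hom}(B', \overline{M})$ with
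image in $\mathcal{T}$. The evaluation map $U' \times U_{2} \to M^{ct}$ gives a
curve over $\CC(U' \times U_{2})$, whose Jacobian extends to the abelian scheme
pulled back from $A_{g}[3]$. Its moduli vary in both directions, since
$\overline{M} \to \overline{M}_{g}$ is finite. By
Proposition \ref{prop-classification}, some points of $U_{2}$ correspond to
exceptional curves. This contradicts the definition of $\mathcal{T}$, so
$\mathcal{T}$ is finite.

Finally, the genus of $B'$ and the cardinality of $B' - U'$ are bounded in terms
of $g$, $b$ and $n$. All the pairs $(B', U')$ therefore occur in finitely many
families over bases of finite type. The sets $\mathcal{T}$ are the fibers of a
constructible subset of a relative scheme of morphisms of bounded degree. The
finite fibers of such a set have bounded cardinality, and this provides
$c(g, b, n)$.
\end{proof}

\end{document}
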